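\documentclass[reqno,11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
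\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title[Derivation of the fluid dynamics of white dwarfs]{Derivation of the Euler-Poisson dynamics of white dwarfs from the quantum mechanics of electrons and nuclei}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chandrasekhar's model describes a white dwarf by the compressible Euler-Poisson system with the pressure of a degenerate relativistic electron gas. Its equilibria are known to arise from quantum mechanics. We derive its dynamics. The microscopic system consists of $N$ pseudo-relativistic electrons and $N/Z$ quantum nuclei, with unregularized Coulomb and Newton forces. When the nuclei move on the exact many-electron Born-Oppenheimer surface, we prove that their density and velocity follow any regular Euler-Poisson solution, of any mass and with a vacuum boundary. The limit is $\alpha\to0$, $\alpha N^{2/3}\to\infty$, where $\alpha$ is the fine structure constant. No further relation between $\alpha$ and $N$ and no ergodicity hypothesis is needed. For flows without shear we prove the same for the full Schr\"odinger equation of electrons and nuclei. In particular, this equation reproduces the homologous collapse of an ultra-relativistic star slightly above the Chandrasekhar mass.
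\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and setup}
In a white dwarf, the nuclei carry the mass and the degenerate electrons supply the pressure. Chandrasekhar's theory \cite{C} merges the two into one self-gravitating fluid. With the total mass normalized to one, its density $\rho$ and velocity $u$ obey the Euler-Poisson system
\begin{equation}\label{EP}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\\
&\rho(\partial_tu+u\cdot\nabla u)+\nabla P(\rho)+\rho\nabla\Phi=0,\qquad \Phi=-\frac{g}{|x|}*\rho .
\end{aligned}\right.
\end{equation}
The pressure is that of a filled Fermi ball of electrons with mass $m\in[0,1]$:
\begin{equation}\label{EOS}
P=\rho A'-A,\qquad A(\rho)=\int_{|p|\le(3\pi^2\rho)^{1/3}}T(p)\,\frac{dp}{4\pi^3},\qquad T(p)=\sqrt{m^2+|p|^2}-m .
\end{equation}
The constant $g\ge0$ is proportional to the power $2/3$ of the physical mass. The Chandrasekhar mass corresponds to the largest number $g_c$ such that
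\begin{equation}\label{gc}
\frac34(3\pi^2)^{1/3}\int\rho^{4/3}dx\ge\frac{g_c}{2}\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dxdy
\end{equation}
for all probability densities $\rho$.

The equilibria of \eqref{EP} have a firm quantum mechanical basis. Lieb and Yau \cite{LY} obtained them from the ground state problem for $N$ gravitating fermions. Hong, Jin and Seok \cite{HJS}, whose paper is our starting point, proved that the Hartree-Fock ground states of \cite{LeLe} converge semiclassically to the kinetic ground states of \cite{JS}, which have the same densities as the fluid equilibria. For a star at rest, the quantum, kinetic and fluid descriptions therefore agree.

This agreement does not extend to a star in motion. The semiclassical limit of the Hartree-Fock dynamics is the collisionless Vlasov equation \cite{DRS,LeSa}, whose moments do not satisfy \eqref{EP}. Moreover, in these one-component models, as in the collapse theorems of \cite{FL,HS}, the inertia is that of the electrons and not that of the nuclei. Yet it is \eqref{EP} that is used to describe the pulsation and the collapse of white dwarfs. To our knowledge, it has not been derived from a microscopic dynamics. We give such a derivation, from a model which contains both species.

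\subsubsection{Quantum formulation}
Fix a positive integer $Z$. Consider $K\ge2$ nuclei of charge $Z$ and mass $M$ at $R=(R_1,\dots,R_K)$, and $N=ZK$ electrons of spin $\frac12$. Gravity acts between the nuclei. Take the reduced Planck constant and the speed of light equal to one, and let $\alpha$ and $G_{\rm N}$ be the fine structure constant and Newton's constant. We measure lengths in units of $N^{1/3}$ and divide the energy by $N$. The resulting parameters are
\[
\hbar=N^{-1/3},\qquad\eta=\frac{\hbar}{\sqrt{ZM}},\qquad\Lambda=\alpha N^{2/3},\qquad g=G_{\rm N}\Big(\frac MZ\Big)^2N^{2/3}.
\]
Here $\hbar$ and $\eta$ are the semiclassical parameters of the electrons and of the nuclei. The electronic Hamiltonian is
\begin{gather*}
H_R=\underbrace{\frac1N\sum_{i=1}^NT(-i\hbar\nabla_{x_i})}_{\text{kinetic energy}}+\underbrace{\frac{\Lambda}{N^2}V(x,R)}_{\text{Coulomb energy}},\\
V=\sum_{i<j}\frac1{|x_i-x_j|}-\sum_{i,k}\frac{Z}{|x_i-R_k|}+\sum_{k<l}\frac{Z^2}{|R_k-R_l|}.
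\end{gather*}
An \emph{electronic state} is a normalized $\psi\in\bigwedge^NL^2(\R^3;\mathbb C^2)$ of class $H^{1/2}$, and a \emph{configuration} is an $R$ with distinct entries. The Born-Oppenheimer surface is
\[
E(R)\coloneqq\inf_\psi\cE(R,\psi),\qquad\cE(R,\psi)\coloneqq\langle\psi,H_R\psi\rangle .
\]
Put $v_k=-i\eta\nabla_{R_k}$ and $G(R)=K^{-2}\sum_{k<l}|R_k-R_l|^{-1}$. In a suitable unit of time, the Schr\"odinger equation reads
\begin{equation}\label{Sch}
i\frac\eta K\,\partial_t\Psi_t=\bH\Psi_t ,
\end{equation}
where $\bH$ is one of the two Hamiltonians
\begin{align*}
\bH_{\rm BO}&=\frac1{2K}\sum_{k=1}^K|v_k|^2+E(R)-gG(R)&&\text{on }L^2(\R^{3K}),\\
\bH_{\rm full}&=\frac1{2K}\sum_{k=1}^K|v_k|^2+H_R-gG(R)&&\text{on }L^2(\R^{3K})\otimes\textstyle\bigwedge^NL^2(\R^3;\mathbb C^2).
\end{align*}
In the first, the electrons are always in their exact many-body ground state. In the second they are dynamical. We impose no statistics on the nuclei, so our estimates hold on every symmetry subspace.

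Throughout, $\eta\le\hbar$ and $0<\alpha\le\alpha_0$, where $\alpha_0\in(0,1)$ depends only on $Z$ and is fixed after Lemma \ref{lem:coulomb}. Then $E$ is upper semicontinuous and $-1\le E\le\Lambda G$. Every singular term involving a nucleus is infinitesimally form bounded by $-\Delta_R$. The electron repulsion is positive and form bounded by Kato's inequality. Hence, for every $g$, both Hamiltonians are defined by closed semibounded forms. The form domain $\cQ$ is $H^1(\R^{3K})$ for $\bH_{\rm BO}$, and $\{\Psi\in L^2:\nabla_R\Psi,\,|\nabla_x|^{1/2}\Psi\in L^2\}$ for $\bH_{\rm full}$.

\subsubsection{Euler-Poisson formulation}
A star has a free boundary, and it is convenient to describe it by the Fermi energy $h=A'(\rho)$, continued by nonpositive values into the vacuum. The inverse function of $A'$ is
\[
\varrho(e)=\frac{(e^2+2me)^{3/2}}{3\pi^2},\qquad e\ge0 .
\]
We write $h_\pm=\max\{\pm h,0\}$.

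\begin{definition}\label{def:regular}
A \emph{regular solution} of \eqref{EP} on $[0,t_1]$ is a pair
\[
h\in C^1([0,t_1]\times\R^3),\qquad u\in C([0,t_1];H^4(\R^3))\cap C^1([0,t_1];H^3(\R^3))
\]
with the following properties. The function $h$ equals a nonpositive constant outside a fixed ball, $\rho\coloneqq\varrho(h_+)$ has integral one, and for some constant $C$,
\begin{equation}\label{regular}
\begin{aligned}
\big|\partial_th+u\cdot\nabla h+P'(\rho)\dv u\big|&\le Ch_-,\\
\big|\partial_tu+u\cdot\nabla u+\nabla(h+\Phi)\big|^2&\le Ch_- .
\end{aligned}
\end{equation}
The solution is \emph{shear-free} if $\Sigma\coloneqq\frac12(\nabla u+\nabla u^{\mathsf T})-\frac13(\dv u)I$ vanishes on $\{\rho>0\}$.
\end{definition}

\begin{remark}\label{rem:examples}
On $\{\rho>0\}$, the conditions \eqref{regular} are exactly \eqref{EP}. Both of the usual kinds of vacuum boundary are included.
\begin{enumerate}[$(i)$]
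\item Suppose that $(h,u)$ is smooth up to the boundary of a smooth bounded moving domain $\Omega_t$ and solves \eqref{EP} there, with $h>0$ inside and $h=0$, $\nabla h\ne0$ on $\partial\Omega_t$ (a physical vacuum). Extend $u$ smoothly with compact support, and extend $h$ smoothly by negative values which are constant far away. The two residuals in \eqref{regular} are bounded Lipschitz functions vanishing on $\Omega_t$, and $h_-$ is comparable to $\min\{1,\dist(x,\Omega_t)\}$. So \eqref{regular} holds.
\item For $m>0$, the system is symmetric hyperbolic in the variables $(\rho^{1/3},u)$, also at $\rho=0$. Makino's method \cite{M} gives a regular solution with $h\ge0$ on some time interval, for all compactly supported data of mass one with $(\rho^{1/3},u)\in H^4$.
\end{enumerate}
\end{remark}

\subsection{Statement of the main results}
For probability measures on $\R^3$, let
\[
d(\mu,\mu')^2=\inf_\pi\iint\min\{1,|x-y|^2\}\,d\pi(x,y),
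\]
where $\pi$ runs over the couplings of $\mu$ and $\mu'$. This distance metrizes weak convergence. With $\mu_R=\frac1K\sum_k\delta_{R_k}$, the deviations of the nuclei from the fluid density and velocity are measured by
\[
\bd_t(R)\coloneqq d(\mu_R,\rho(t)),\qquad\cK_t\coloneqq\frac1{2K}\sum_{k=1}^K|v_k-u(t,R_k)|^2 .
\]
For a normalized initial state $\Psi_0\in\cQ$, we set
\[
\varepsilon_0\coloneqq\langle\Psi_0,(\bd_0+\cK_0)\Psi_0\rangle+\Big(\langle\Psi_0,E\,\Psi_0\rangle-\int A(\rho(0))\,dx\Big)_+,
\]
with $H_R$ in place of $E$ for the full model. Finally, put
\[
\delta\coloneqq\alpha^{1/7}+\Lambda^{-1/2}.
\]

\begin{theorem}[Born-Oppenheimer dynamics]\label{thm:BO}
Let $m\in[0,1]$ and $g\ge0$, and let $(h,u)$ be a regular solution of \eqref{EP} on $[0,t_1]$. There is a constant $C$, depending only on $Z,m,g$ and $(h,u)$, such that every normalized solution of \eqref{Sch} with $\bH=\bH_{\rm BO}$ and $\Psi_0\in\cQ$ satisfies
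\[
\sup_{0\le t\le t_1}\big\langle\Psi_t,\big(\bd_t+\min\{1,\cK_t\}\big)\Psi_t\big\rangle\le C(\varepsilon_0+\delta)^{1/2}.
\]
\end{theorem}

\begin{theorem}[Full dynamics]\label{thm:full}
If in addition $(h,u)$ is shear-free, then every normalized solution of \eqref{Sch} with $\bH=\bH_{\rm full}$ and $\Psi_0\in\cQ$ satisfies
\[
\sup_{0\le t\le t_1}\big\langle\Psi_t,\big(\bd_t+\min\{1,\cK_t\}\big)\Psi_t\big\rangle\le C\Big(\varepsilon_0+\delta+\frac\eta\hbar\Big)^{1/2}.
\]
\end{theorem}

Suitable initial states always exist.

\begin{proposition}\label{prop:data}
Given a regular solution and parameters with $\delta$ small enough, there is in both models a normalized $\Psi_0\in\cQ$ with $\varepsilon_0\le C\delta$. If $u(0)$ is a gradient, $\Psi_0$ can be taken symmetric in the nuclei.
\end{proposition}

The collapsing solutions of Goldreich and Weber \cite{GW} are shear-free. This gives the following consequence.

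\begin{corollary}[Collapse above the Chandrasekhar mass]\label{cor:collapse}
Let $m=0$. There is $g_1>g_c$ such that for each $g\in(g_c,g_1)$ there are a compactly supported probability density $\rho_0$, a time $t_c<\infty$ and a continuous function $\lambda$, strictly decreasing from $\lambda(0)=1$ to $\lambda(t_c)=0$, with the following property. Suppose that $\alpha\to0$, $\alpha N^{2/3}\to\infty$, $M\to\infty$, and that $\varepsilon_0\to0$ for the fluid data $(\rho_0,0)$. Then, under the dynamics generated by $\bH_{\rm full}$,
\[
\mu_R\to\lambda(t)^{-3}\rho_0\big(\cdot/\lambda(t)\big)\quad\text{weakly, in probability, for every }t\in[0,t_c).
\]
\end{corollary}

\begin{remark}
\begin{enumerate}[$(i)$]
\item In a carbon white dwarf, $N\approx10^{57}$, $\alpha\approx1/137$, $\Lambda\approx10^{36}$ and $\eta/\hbar\approx1/360$. It is therefore important that $\alpha$ and $\eta/\hbar$ may tend to zero arbitrarily slowly as $N\to\infty$. The exponents and the constants are not optimized.

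\item There is no restriction on the mass, and no symmetry is assumed. For $g=0$ we obtain the compressible Euler equations with degeneracy pressure. The proof also shows that the electrons fill the moving Fermi sea $\{T(p)<h(t,x)\}$; see Remark \ref{rem:sea}. At equilibrium this is the kinetic ground state of \cite{JS,HJS}.

\item Compressible Euler equations were derived from Hamiltonian dynamics with a weak noise in \cite{OVY}, and from fermionic quantum dynamics under ergodicity and other hypotheses in \cite{NY}. Unconditional derivations are known for dilute hard spheres \cite{DHM} and for condensed bosons \cite{CSWZ}, where the pressure comes from a short-range pair potential. For Coulomb particles of one sign, pressureless or incompressible equations were obtained in \cite{S,GP,HI,Ro}. The closest results in spirit are the limits from ion dynamics to the isothermal Euler equations \cite{HK,BCY}. There the electrons are replaced from the outset by a Maxwell-Boltzmann law. Here the equation of state and the isotropy of the stress must be extracted from the interacting $N$-electron problem. For the stability of gravitating electrons and nuclei we refer to \cite{LT} and \cite[Chapter 13]{LS}, and for recent work on collapse at the fluid level to \cite{CL}.

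\item We do not justify the Born-Oppenheimer approximation itself for flows with shear. That would require showing that scattering relaxes a distorted Fermi surface. We also do not treat shocks, or fixed $\alpha>0$, where \eqref{EOS} acquires Coulomb corrections \cite{Sal}.
\end{enumerate}
\end{remark}

The proof uses the relative energy method of Dafermos \cite{D} and Brenier \cite{B}, in the form given to it for Coulomb particles in \cite{S,GP}. One has to bound the difference between the microscopic and the fluid stress \emph{linearly} by the relative energy. The obstacle is a shear of the Fermi surface. It changes the stress to first order and the energy only to second order. This is the usual closure problem of hydrodynamic limits.

The main new step is an operation on density matrices which cools the slow electrons to a local Fermi ball and leaves the fast ones alone (Lemma \ref{lem:cool}). It respects the Pauli principle and moves charge only over distances much shorter than the screening length. Comparison with the cooled state shows that the slow electrons in a ground state are nearly isotropic, for \emph{every} nuclear configuration of bounded energy, however disordered. The remaining parts of the stress are bounded linearly by the relative energy. Above the Chandrasekhar mass there is a second obstacle, since collapsed configurations have very negative energy. We switch off gravity on such configurations, and show afterwards that this hardly changes the wave function in norm.

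\subsection{Notations}
We write $\phi_\sigma=|x|^{-1}*\sigma$ and
\[
D(\sigma)=\frac12\int\sigma\phi_\sigma=\frac1{8\pi}\int|\nabla\phi_\sigma|^2,\qquad\text{so that}\qquad\Big|\int c\,\sigma\Big|\lesssim\|\nabla c\|_{L^2}D(\sigma)^{1/2}
\]
for $c\in\dot H^1(\R^3)$. For an operator $0\le\gamma\le1$ on $L^2(\R^3;\mathbb C^2)$, we put $\sigma_\gamma(x)=N^{-1}\Tr_{\mathbb C^2}\gamma(x,x)$ and $\cT(\gamma)=N^{-1}\Tr(T(-i\hbar\nabla)\gamma)$. For an electronic state $\psi$, the symbols $\sigma_\psi$ and $\cT$ refer to its one-particle density matrix $\gamma_\psi$, which has trace $N$. We set $\cC=\Lambda N^{-2}\langle\psi,V\psi\rangle$, so that $\cE=\cT+\cC$.

Let $u\in H^4(\R^3)$ be a vector field with flow $X_s$. It acts on configurations by $X_sR=(X_sR_k)_k$. It acts on one-particle wave functions by the unitary group $e^{-sL_u}$, $L_u=u\cdot\nabla+\frac12\dv u$, which is strongly continuous on $H^r$ for $0\le r\le1$. We put $\psi_s=(e^{-sL_u})^{\otimes N}\psi$ and denote by $\nabla_u$ the derivative at $s=0$ when all particles are moved. For example, $\nabla_u\cE=\frac{d}{ds}\cE(X_sR,\psi_s)|_{s=0}$. Such distortions were used in molecular theory by Hunziker \cite{Hu}.

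Implicit constants never depend on $N,\alpha,\eta,R$ or the quantum state. In Sections \ref{sec:electro} and \ref{sec:gas} they depend only on $Z$, unless stated otherwise.

\subsection{Outline of the paper}
Section \ref{sec:electro} contains the estimates for the Coulomb and gravitational energies. In Section \ref{sec:gas} we compute the stress of the electrons and prove its isotropy. Section \ref{sec:relative} combines these results in an inequality for the relative energy at a fixed configuration. The main results are proved in Section \ref{sec:proof}.

\section{Electrostatic inequalities}\label{sec:electro}

\subsection{Known inequalities}
We use five results from the theory of the stability of matter.

\begin{lemma}\label{lem:known}
Let $0\le\gamma\le1$ have finite kinetic energy, and let $\psi$ be an electronic state.
\begin{enumerate}[$(i)$]
\item \textup{(Daubechies \cite{Dau})} $\int\sigma_\gamma^{4/3}\lesssim N^{-1}\Tr(|\hbar\nabla|\gamma)$.
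\item \textup{(Lieb-Oxford \cite{LO})}
$N^{-2}\langle\psi,\sum_{i<j}|x_i-x_j|^{-1}\psi\rangle\ge D(\sigma_\psi)-1.68\,\hbar^2\int\sigma_\psi^{4/3}$.
\item \textup{(Lieb \cite{L1})} If $\Tr\gamma=N$, then $\gamma$ is the one-particle density matrix of a mixture of electronic states in which $N^{-2}\sum_{i<j}|x_i-x_j|^{-1}$ has expectation at most $D(\sigma_\gamma)$.
\item \textup{(Lieb-Yau \cite[Theorem 5]{LY2})}
$\langle\psi,\sum_i\max_{j\ne i}|x_i-x_j|^{-1}\psi\rangle\lesssim\Tr(|\nabla|\gamma_\psi)$.
\item \textup{(Baxter, Lieb-Yau; see \cite[Theorem 5.4]{LS})} With $\dist(x,R)=\min_k|x-R_k|$,
\[
V\ge-\sum_i\frac{2Z+1}{\dist(x_i,R)}+\frac{Z^2}4\sum_k\max_{l\ne k}\frac1{|R_k-R_l|}.
\]
\end{enumerate}
\end{lemma}

Since $|p|\le1+T(p)$, part $(i)$ gives $\int\sigma_\psi^{4/3}\lesssim1+\cT$.

\subsection{Coulomb energy and stress}
Let $\sigma$ be bounded with compact support, and let $u$ be bounded and Lipschitz. The Maxwell identity $-4\pi\sigma\nabla\phi_\sigma=\dv(\nabla\phi_\sigma\otimes\nabla\phi_\sigma-\frac12|\nabla\phi_\sigma|^2I)$ gives
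\begin{equation}\label{maxwell}
\Big|\int\sigma\,u\cdot\nabla\phi_\sigma\Big|\lesssim\|\nabla u\|_{L^\infty}D(\sigma).
\end{equation}
The next lemma extends this to point charges. It is an elementary variant of the commutator estimates of \cite{S,RS}.

\begin{lemma}\label{lem:points}
Let charges $e_a\in\R$ sit at finitely many distinct points $y_a$, and put $W=\sum_{a<a'}e_ae_{a'}|y_a-y_{a'}|^{-1}$. Let $\sigma$ be obtained by spreading $e_a$ uniformly over the ball $B(y_a,r_a)$, where $0<r_a\le\frac14\min_{a'\ne a}|y_a-y_{a'}|$. Then there is a vector field $\tilde u$ with $\|\nabla\tilde u\|_{L^\infty}\lesssim\|\nabla u\|_{L^\infty}$ and $\|\tilde u-u\|_{L^\infty}\le2\|\nabla u\|_{L^\infty}\max_ar_a$ such that
\[
D(\sigma)=W+\frac35\sum_a\frac{e_a^2}{r_a},\qquad\nabla_uW=\int\sigma\,\tilde u\cdot\nabla\phi_\sigma .
\]
\end{lemma}

\begin{proof}
The first identity is Newton's theorem. The balls $B(y_a,2r_a)$ are disjoint. Take a smooth $0\le\zeta\le1$, equal to one on $B(0,1)$ and supported in $B(0,2)$, and set
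\[
\tilde u(x)=u(x)+\sum_a\zeta\Big(\frac{x-y_a}{r_a}\Big)\big(u(y_a)-u(x)\big).
\]
This field has the stated bounds and equals $u(y_a)$ on $B(y_a,r_a)$. A ball exerts no net force on itself, and two disjoint balls act on each other like point charges. This gives the second identity.
\end{proof}

For a configuration $R$, define
\[
r_k=\min\Big\{\hbar,\ \frac14\min_{l\ne k}|R_k-R_l|\Big\},\qquad B_k=B(R_k,r_k),\qquad\cN=\frac\hbar K\sum_k\frac1{r_k}.
\]
Let $\nu$ be the probability density obtained from $\mu_R$ by spreading the $k$th atom uniformly over $B_k$. Since $1/K=Z\hbar^3$ and $\Lambda\hbar^2=\alpha$, we have
\begin{equation}\label{G}
G(R)=D(\nu)-\tfrac35Z\hbar^2\cN,\qquad0\le\phi_{\mu_R}-\phi_\nu\le\frac{Z\hbar^3}{\dist(\cdot,R)} .
\end{equation}

\begin{lemma}[Coulomb estimates]\label{lem:coulomb}
There is $C_0=C_0(Z)\ge1$ such that $\cC_+\coloneqq\cC+C_0\alpha(1+\cT)$ satisfies, for all $R$ and $\psi$,
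\begin{gather}
\alpha(1+\cT+\cN)+\Lambda D(\sigma_\psi-\nu)\lesssim\cC_+,\label{Ca}\\
|\nabla_u\cC|\lesssim\|\nabla u\|_{L^\infty}\cC_+ .\label{Cb}
\end{gather}
Moreover, if $0\le\gamma'\le1$, $\Tr\gamma'=N$ and $\cT(\gamma')<\infty$, then
\begin{equation}\label{Cc}
\begin{aligned}
\cT+\Lambda D(\sigma_\psi-\nu)\le{}&\cT(\gamma')+\Lambda D(\sigma_{\gamma'}-\nu)+\cE(R,\psi)-E(R)\\
&+C\alpha(1+\cT)+C\alpha(1+\cT)^{3/4}\cN^{1/4}.
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
We first estimate $\cA\coloneqq\hbar\int\sigma_\psi(x)\dist(x,R)^{-1}dx$. Kato's inequality, the extension theorem for $H^{1/2}$ on a ball and scaling give
\[
\int_{B_k}\frac{|\varphi(x)|^2}{|x-R_k|}dx\lesssim\iint_{B_k\times B_k}\frac{|\varphi(x)-\varphi(y)|^2}{|x-y|^4}dxdy+\frac1{r_k}\int_{B_k}|\varphi|^2dx .
\]
The balls are disjoint. Summing over $k$, we get $\dist(\cdot,R)^{-1}\lesssim|\nabla|+w$ as quadratic forms, where $w(x)=\max_k\min\{r_k^{-1},|x-R_k|^{-1}\}$. Since $\hbar^4\int w^4\lesssim\hbar^4\sum_kr_k^{-1}\le\cN$, H\"older's inequality and Lemma \ref{lem:known} $(i)$ yield
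\begin{equation}\label{A}
\cA\lesssim1+\cT+(1+\cT)^{3/4}\cN^{1/4}.
\end{equation}
By Lemma \ref{lem:known} $(v)$, $\cC\ge-(2Z+1)\alpha\cA+\frac{Z\alpha}{16}(\cN-1)$. With \eqref{A} and Young's inequality, we can therefore choose $C_0$ such that
\begin{equation}\label{TNA}
\alpha(1+\cT+\cN+\cA)\lesssim\cC_+ .
\end{equation}

By Lemma \ref{lem:known} $(ii)$ and \eqref{G},
\begin{equation}\label{lower}
\cC\ge\Lambda D(\sigma_\psi-\nu)-\tfrac35Z\alpha\cN-C\alpha(1+\cT+\cA).
\end{equation}
Together with \eqref{TNA}, this proves \eqref{Ca}. By Lemma \ref{lem:known} $(iii)$ and \eqref{G},
\[
E(R)\le\cT(\gamma')+\Lambda D(\sigma_{\gamma'}-\nu)-\tfrac35Z\alpha\cN .
\]
When this is combined with \eqref{lower}, the terms $\frac35Z\alpha\cN$ cancel, and \eqref{A} gives \eqref{Cc}.

For \eqref{Cb}, apply Lemma \ref{lem:points} and \eqref{maxwell} to all $N+K$ charges. Use the radii $\ell_a/4$, where $\ell_a$ is the distance from the charge $a$ to the nearest other charge. For almost every $x$ we get
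\[
|\nabla_uV|\lesssim\|\nabla u\|_{L^\infty}\Big(V+\frac{12}5\sum_a\frac{e_a^2}{\ell_a}\Big).
\]
For the $i$th electron, $\ell_a^{-1}\le\max_{j\ne i}|x_i-x_j|^{-1}+\dist(x_i,R)^{-1}$. For the $k$th nucleus, $\ell_a^{-1}\le r_k^{-1}+\sum_i\one_{B_k}(x_i)\dist(x_i,R)^{-1}$. By Lemma \ref{lem:known} $(iv)$, the expectation of $\Lambda N^{-2}\sum_ae_a^2/\ell_a$ is thus at most $C\alpha(1+\cT+\cN+\cA)$, and \eqref{TNA} concludes the proof.
\end{proof}

We now fix $\alpha_0=1/(2C_0)$. Then
\begin{equation}\label{coercive}
\tfrac12(1+\cT)+\cC_+\le1+\cE .
\end{equation}
In particular $1+\cE\ge\frac12$.

\subsection{Gravitational energy}
The concentration of a probability measure at scale $\ell$ is measured by
\[
Q_\ell(\mu)=\iint e^{-|x-y|^2/\ell^2}d\mu(x)d\mu(y).
\]
If it is small, gravity is dominated by the electronic energy.

\begin{lemma}\label{lem:gravity}
For $\ell\ge\hbar$ and all $R$ and $\psi$,
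\[
0\le G(R)\le D(\nu)\le\frac1\ell+C_1\big(Q_\ell(\mu_R)^{1/3}+\Lambda^{-1}\big)(1+\cE),
\]
where $C_1$ depends only on $Z$.
\end{lemma}

\begin{proof}
Take a smooth $0\le\zeta\le1$, equal to one on $B(0,2)$ and supported in $B(0,3)$. For $j\in\mathbb Z^3$ put $\zeta_j(x)=\zeta(x/\ell-j)$. If $|x-y|\le\ell$, then $\zeta_j(x)=\zeta_j(y)=1$ for some $j$. Hence
\[
D(\nu)\le\ell^{-1}+S,\qquad S\coloneqq\sum_jD(\zeta_j\nu).
\]
Write $Q=Q_\ell(\mu_R)$ and $\phi_j=\phi_{\zeta_j\nu}$. The mass of $\zeta_j\nu$ is at most $\mu_R(B(\ell j,4\ell))\lesssim Q^{1/2}$. So, by interpolation and the Sobolev inequality,
\[
\|\phi_j\|_{L^4}^4\lesssim\|\phi_j\|_{L^{3,\infty}}^2\|\phi_j\|_{L^6}^2\lesssim Q\,D(\zeta_j\nu).
\]
Also $\|\phi_j\nabla\zeta_j\|_{L^2}\le\|\phi_j\|_{L^6}\|\nabla\zeta\|_{L^3}$. The supports of the $\zeta_j$ have bounded overlap, so $c=\sum_j\zeta_j\phi_j$ satisfies $\|\nabla c\|_{L^2}^2\lesssim S$ and $\|c\|_{L^4}^4\lesssim QS$. Therefore
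\[
2S=\int c\,(\nu-\sigma_\psi)+\int c\,\sigma_\psi\lesssim S^{1/2}D(\nu-\sigma_\psi)^{1/2}+(QS)^{1/4}\|\sigma_\psi\|_{L^{4/3}} .
\]
This gives $S\lesssim D(\nu-\sigma_\psi)+Q^{1/3}\int\sigma_\psi^{4/3}$. We conclude by \eqref{Ca} and \eqref{coercive}.
\end{proof}

\section{The degenerate electron gas}\label{sec:gas}

From now on $\Lambda\ge1$, so that $\hbar\le\alpha^{1/2}$. We set
\begin{equation}\label{b}
b=\alpha^{2/7},\qquad\text{and note that}\qquad\hbar\le b\le1,\qquad\frac\hbar b\le\alpha^{3/14}.
\end{equation}
The length $\hbar/b$ lies between the Fermi wavelength $\hbar$ and the screening length $\hbar/\sqrt\alpha$.

\subsection{Coherent states}
We use coherent states as in \cite{L2}, but with compact support in momentum. Fix a smooth even function $\omega\ge0$, supported in the unit ball, with $\|\omega\|_{L^2}=1$. Put $\omega_b(p)=b^{-3/2}\omega(p/b)$. We work in the representation in which $-i\hbar\nabla$ is multiplication by $\xi$, and let $\varphi_{y,p}$ be the function represented by $\omega_b(\xi-p)e^{-iy\cdot\xi/\hbar}$. Then $|\varphi_{y,p}(x)|^2=\kappa(x-y)$, where $\kappa$ is an even probability density with $\int|x|^2\kappa\lesssim(\hbar/b)^2$. Define
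\[
\Op(a)=\frac1{(2\pi\hbar)^3}\iint a(y,p)\,|\varphi_{y,p}\rangle\langle\varphi_{y,p}|\,dydp\otimes1_{\mathbb C^2}.
\]
This map preserves positivity, and $\Op(1)=1$. The Husimi function of $0\le\gamma\le1$ is $f(y,p)=\frac12\Tr(\gamma\,|\varphi_{y,p}\rangle\langle\varphi_{y,p}|\otimes1_{\mathbb C^2})$. It satisfies $0\le f\le1$ and
\[
\frac1N\Tr(\gamma\Op(a))=\int af\,d\Gamma,\qquad d\Gamma\coloneqq\frac{dydp}{4\pi^3}.
\]

Write $\zeta=(\xi-\xi')/\hbar$ and $\bar\xi=(\xi+\xi')/2$. Multiplication by $c(x)$ has the kernel $c(\xi,\xi')\coloneqq(2\pi\hbar)^{-3}\hat c(\zeta)$, where $\hat c(\zeta)=\int c\,e^{-ix\cdot\zeta}dx$. Integrating in $y$, we see that $\Op(c(y)a(p))$ has the kernel $c(\xi,\xi')\,[a](\xi,\xi')$, where
\[
[a](\xi,\xi')\coloneqq\int a(p)\,\omega_b(\xi-p)\,\omega_b(\xi'-p)\,dp .
\]
In particular, $\Op(a(p))$ is the Fourier multiplier $[a](\xi,\xi)$, and $\Op(c(y))$ is multiplication by $c*\kappa$, with kernel $c(\xi,\xi')[1](\xi,\xi')$. We have
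\begin{equation}\label{overlap}
0\le[1]\le1,\qquad1-[1]=\tfrac12\|\omega_b(\xi-\cdot)-\omega_b(\xi'-\cdot)\|_{L^2}^2\lesssim\frac\hbar b|\zeta| .
\end{equation}

\begin{lemma}[Kinetic energy and stress]\label{lem:stress}
Let $f$ be the Husimi function of $\gamma_\psi$, and let $\Pi_{ij}(p)=p_ip_j/\sqrt{m^2+|p|^2}$. Then
\[
\Big|\cT-\int Tf\,d\Gamma\Big|\le b,\qquad\Big|\nabla_u\cT+\int(\nabla u:\Pi)f\,d\Gamma\Big|\lesssim\|u\|_{H^4}\Big(b+\frac\hbar b\Big)(1+\cT).
\]
\end{lemma}

\begin{proof}
The first bound holds because $T$ is $1$-Lipschitz. For $\psi\in H^1$ we have $\nabla_u\cT=N^{-1}\Tr(\gamma_\psi[L_u,T])$. The form bound proved below extends this to $H^{1/2}$. With summation over repeated indices, $[L_u,T]+\Op(\nabla u:\Pi)$ has the kernel
\[
i\,u_i(\xi,\xi')\Big(\zeta_j[\Pi_{ij}](\xi,\xi')-\bar\xi_i\,\frac{T(\xi)-T(\xi')}\hbar\Big).
\]
The function $\Pi_{ij}=p_i\partial_jT$ is Lipschitz uniformly in $m$, and $|\nabla T|\le1$. Hence
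\[
\bar\xi_i\,\frac{T(\xi)-T(\xi')}\hbar=\int_{-1/2}^{1/2}\bar\xi_i\zeta_j\partial_jT(\bar\xi+s\hbar\zeta)\,ds=\zeta_j\Pi_{ij}(\bar\xi)+O(\hbar|\zeta|^2).
\]
In the integral defining $[\Pi_{ij}]$ we have $|p-\bar\xi|\le b$. Using \eqref{overlap} and
\begin{equation}\label{xibar}
|\bar\xi|\le|\xi|^{1/2}|\xi'|^{1/2}+\hbar|\zeta| ,
\end{equation}
we get
\[
\big|[\Pi_{ij}]-\Pi_{ij}(\bar\xi)\big|\lesssim b+(1-[1])|\bar\xi|\lesssim b+\hbar|\zeta|+\frac\hbar b|\zeta||\xi|^{1/2}|\xi'|^{1/2}.
\]
Since $\int(|\zeta|+|\zeta|^2)|\hat u|\,d\zeta\lesssim\|u\|_{H^4}$, Schur's test shows that
\[
\pm\big([L_u,T]+\Op(\nabla u:\Pi)\big)\lesssim\|u\|_{H^4}\Big(b+\frac\hbar b\Big)(1+|\hbar\nabla|).\qedhere
\]
\end{proof}

Together with \eqref{Cb} and \eqref{coercive}, the lemma gives the rough bound
\begin{equation}\label{rough}
|\nabla_u\cE|\lesssim\|u\|_{H^4}(1+\cE).
\end{equation}

\subsection{Cooling the slow electrons}
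Fix $k_0\ge1$ and let $\B=\{|p|\le k_0\}$. Let $\gamma=\gamma_\psi$ have the Husimi function $f$. The density of the slow electrons and the corresponding Fermi ball are
\[
\rho_<(y)=\int_\B f(y,p)\frac{dp}{4\pi^3},\qquad f'(y,p)=\one_{\{T(p)<A'(\rho_<(y))\}}.
\]
Since $f\le1$, we have $f'\le\one_\B$. Let $\theta$ be the Fourier multiplier $\Op(\one_{\B^c})$, and define
\[
\gamma_>=\sqrt\theta\,\gamma\sqrt\theta,\qquad\gamma'=\gamma_>+\Op(f'),\qquad X=\int_\B T(f-f')\,d\Gamma .
\]

\begin{lemma}[Cooling]\label{lem:cool}
We have $0\le\gamma'\le1$, $\Tr\gamma'=N$ and $\sigma_{\gamma'}=\sigma_{\gamma_>}+\rho_<*\kappa$. Moreover,
\begin{gather}
\int\sigma_{\gamma_>}^{4/3}\lesssim\int_{\B^c}|p|f\,d\Gamma,\label{fast}\\
\cT(\gamma')\le\cT(\gamma)-X+2b,\label{gain}\\
\Lambda D(\sigma_\gamma-\sigma_{\gamma'})\lesssim k_0^3\,\frac\alpha{b^2}.\label{cost}
\end{gather}
\end{lemma}

\begin{proof}
We have $0\le\gamma'\le\theta+\Op(\one_\B)=1$ and $N^{-1}\Tr\gamma'=\int_{\B^c}f\,d\Gamma+\int f'd\Gamma=1$. The formula for $\sigma_{\gamma'}$ is immediate. The multiplier $|\xi|\theta(\xi)$ is at most $\Op((|p|+b)\one_{\B^c})$, so \eqref{fast} follows from Lemma \ref{lem:known} $(i)$. In the same way,
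\[
\cT(\gamma')\le\int_{\B^c}(T+b)f\,d\Gamma+\int(T+b)f'\,d\Gamma=\int Tf\,d\Gamma-X+b ,
\]
and Lemma \ref{lem:stress} gives \eqref{gain}.

For \eqref{cost}, let $c\in C_c^\infty(\R^3)$. Then $\int c\,(\sigma_\gamma-\sigma_{\gamma'})=N^{-1}\Tr(\gamma Y)$, where
\[
Y=c-\sqrt\theta\,c\sqrt\theta-\Op\big((c*\kappa)(y)\one_\B(p)\big).
\]
This operator has the kernel $c(\xi,\xi')z(\xi,\xi')$ with
\[
z=1-\sqrt{\theta(\xi)\theta(\xi')}-[1]\,[\one_\B].
\]
By the Cauchy-Schwarz inequality,
\[
0\le[\one_\B]\le\sqrt{(1-\theta(\xi))(1-\theta(\xi'))},\qquad0\le[\one_{\B^c}]\le\sqrt{\theta(\xi)\theta(\xi')}.
\]
The first inequality gives $z\ge0$. The second gives
\[
z\le1-[1]\,[\one_{\B^c}]-[1]\,[\one_\B]=1-[1]^2\lesssim\frac\hbar b|\zeta| .
\]
Also $z=0$ if both $|\xi|$ and $|\xi'|$ exceed $k_0+1$. By Plancherel's theorem, the Hilbert-Schmidt norm of $Y$ therefore satisfies
\[
\|Y\|_{\rm HS}^2\lesssim k_0^3\hbar^{-3}\Big(\frac\hbar b\Big)^2\|\nabla c\|_{L^2}^2 .
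\]
The Pauli principle gives $\|\gamma\|_{\rm HS}^2\le N=\hbar^{-3}$. Hence $|\int c\,(\sigma_\gamma-\sigma_{\gamma'})|\lesssim k_0^{3/2}(\hbar/b)\|\nabla c\|_{L^2}$. By duality, $D(\sigma_\gamma-\sigma_{\gamma'})\lesssim k_0^3\hbar^2/b^2$, which is \eqref{cost}.
\end{proof}

\begin{proposition}[Isotropy of ground states]\label{prop:iso}
Suppose that $\cE(R,\psi)\le E(R)+\alpha$ and $\cE(R,\psi)\le E_0$. Then, with a constant depending only on $Z$, $k_0$ and $E_0$,
\[
\int_\B T\,|f-f'|\,d\Gamma\lesssim\alpha^{1/7}+\cC_+ .
\]
\end{proposition}

\begin{proof}
By \eqref{coercive} and \eqref{Ca}, the quantities $\cT$ and $\alpha\cN$ are bounded. So the last line of \eqref{Cc} is $O(\alpha^{3/4})$. By \eqref{cost}, \eqref{Ca} and the Cauchy-Schwarz inequality for $D$,
\[
\Lambda D(\sigma_{\gamma'}-\nu)-\Lambda D(\sigma_\psi-\nu)\lesssim\frac\alpha{b^2}+\frac{\sqrt{\alpha\,\cC_+}}{b}.
\]
Inserting this and \eqref{gain} in \eqref{Cc}, we obtain
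\begin{equation}\label{X}
X\lesssim\alpha^{2/7}+\alpha^{3/14}\sqrt{\cC_+}.
\end{equation}

Put $e(y)=A'(\rho_<(y))$, so that $e\le k_0$. For each $y$, the functions $f\one_\B$ and $f'$ have the same integral in $p$. Hence
\[
X=\int_\B(T-e)(f-f')\,d\Gamma=\int_\B|T-e|\,|f-f'|\,d\Gamma .
\]
Let $\lambda=\alpha^{1/7}$. Where $|T-e|\ge\lambda e$, we have $T\le2\lambda^{-1}|T-e|$. On the shell $|T-e|<\lambda e$, we have $T\le2k_0$. Since $\varrho(e)/e^3$ is nonincreasing, the measure of this shell for $dp/(4\pi^3)$ is
\[
\varrho((1+\lambda)e)-\varrho((1-\lambda)e)\le\big((1+\lambda)^3-(1-\lambda)^3\big)\varrho(e)\le8\lambda\rho_<(y).
\]
As $\int\rho_<\le1$, it follows that
\[
\int_\B T|f-f'|\,d\Gamma\le\frac{2X}\lambda+16k_0\lambda\lesssim\alpha^{1/7}+\alpha^{1/14}\sqrt{\cC_+}\lesssim\alpha^{1/7}+\cC_+ .\qedhere
\]
\end{proof}

\section{The relative energy}\label{sec:relative}

\subsection{Setup}
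Fix a regular solution $(h,u)$. From now on, constants may depend on $Z,m,g$ and $(h,u)$, and we assume that $\delta$ is smaller than a constant of this kind. By \eqref{b}, $\hbar+b+\hbar/b+\Lambda^{-1/2}\lesssim\delta$. We often omit the time variable.

The density $\rho$ is $C^1$ with compact support. It satisfies the continuity equation on all of $\R^3$, because $\varrho'(h)P'(\rho)=\rho$ where $h>0$. The functions $\Phi$, $\nabla\Phi$ and $\partial_t\Phi$ are bounded and Lipschitz in $x$. Put
\[
f_*=\one_{\{T(p)<h(t,y)\}},\qquad\tau(e)=\frac{e^2+2me}{3(e+m)} .
\]
Then $\tau(0)=0$, $\frac13\le\tau'\le\frac23$ and $\tau(T(p))=\frac13\operatorname{tr}\Pi(p)$. Moreover,
\begin{equation}\label{thermo}
P'(\rho)=\tau(h_+),\qquad P(\rho)=\int(h-T)f_*\frac{dp}{4\pi^3}=\int\tau(T)f_*\frac{dp}{4\pi^3}.
\end{equation}
The distance of the electrons from the Fermi sea is measured by
\begin{equation}\label{F}
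\cF\coloneqq\int|T-h|\,|f-f_*|\,d\Gamma=\int(T-h)f\,d\Gamma+\int P(\rho)\,dx .
\end{equation}
The part of $\cF$ coming from $h<0$ controls the matter outside the star, as in the distance used by Rein \cite{Re} for steady stars.

We next cut off gravity on concentrated configurations. Choose $\epsilon>0$ with $gC_1(4\epsilon)^{1/3}\le\frac14$, and then $\ell>0$ such that $Q_\ell(\rho(t))\le\epsilon/2$ for all $t\in[0,t_1]$. Take a smooth $0\le\beta\le1$ with $\beta=1$ on $(-\infty,1]$ and $\beta=0$ on $[2,\infty)$, and set
\[
\chi_0(R)=\beta\Big(\frac{Q_\ell(\mu_R)}\epsilon\Big),\qquad\chi_1(R)=\beta\Big(\frac{Q_\ell(\mu_R)}{2\epsilon}\Big).
\]
Then $\chi_1=1$ on the support of $\chi_0$, and
\begin{equation}\label{chi}
|\nabla_{R_k}\chi_j|+|\Delta_{R_k}\chi_j|\lesssim K^{-1},\qquad j=0,1 .
\end{equation}
For bounded Lipschitz functions $c$,
\begin{equation}\label{BL}
\Big|\int c\,d(\mu-\mu')\Big|\le2\|c\|_{W^{1,\infty}}\,d(\mu,\mu').
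\end{equation}
So there is $d_0>0$ such that $\chi_0=\chi_1=1$ near every $R$ with $\bd_t(R)\le d_0$. Since $\delta$ is small, Lemma \ref{lem:gravity} gives
\begin{equation}\label{cutgrav}
g\chi_1G\le\tfrac12(1+\cE)+g/\ell .
\end{equation}

The relative potential energy is
\[
\cV(t,R,\psi)\coloneqq\cE-g\chi_1G-\int(h+\Phi)\,d\mu_R+\int P(\rho)\,dx-gD(\rho).
\]
Its derivative along the flow, $\dot\cV\coloneqq(\partial_t+\nabla_{u(t)})\cV$, is
\begin{equation}\label{Vdot}
\begin{aligned}
\dot\cV={}&\nabla_u\cE-g\nabla_u(\chi_1G)-\int(\partial_t+u\cdot\nabla)(h+\Phi)\,d\mu_R\\
&+\frac d{dt}\Big(\int P(\rho)\,dx-gD(\rho)\Big).
\end{aligned}
\end{equation}

\subsection{Coercivity and the stress estimate}

\begin{proposition}\label{prop:key}
There is a constant $C_*$ such that $\cW\coloneqq\cV+C_*(\bd_t^2+\delta)$ has the following properties for all $t$, $R$ and $\psi$.
\begin{enumerate}[$(i)$]
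\item $\cF+\cC_++\int h_-\,d\mu_R+\bd_t^2+\delta\lesssim\cW$, and $1+\cE\lesssim1+\cW$.
\item $|\dot\cV|\lesssim\cW$, provided that either $\cE(R,\psi)\le E(R)+\alpha$ or the solution is shear-free.
\item $\cW\le\cE-\int A(\rho)\,dx+C\bd_t+C\delta(1+\cE)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\textbf{\underline{Step 1} (Reduction, and proof of $(iii)$).}
By \eqref{cutgrav}, $\cV\ge\frac12\cE-C$. This proves the second claim of $(i)$. The other left-hand sides in $(i)$ and $(ii)$ are all $O(1+\cE)$. For $\dot\cV$, this follows from \eqref{rough}, \eqref{chi} and
\[
G+|\nabla_uG|\lesssim D(\nu)\lesssim1+\cE,
\]
which is a consequence of Lemma \ref{lem:points}, \eqref{maxwell} and Lemma \ref{lem:gravity}. Fix $E_0$ such that $\cV\ge\frac14(1+\cE)$ whenever $\cE\ge E_0$. If $C_*$ is large, then also $\cW\ge\frac14(1+\cE)$ whenever $\bd_t\ge d_0$. So $(i)$ and $(ii)$ hold in these two cases.

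If $\bd_t\ge d_0$, then $(iii)$ follows from $\cV\le\cE+C$. If $\bd_t\le d_0$, then $\chi_1=1$. By \eqref{G}, \eqref{Ca} and $d(\mu_R,\nu)\le\hbar$,
\begin{equation}\label{relgrav}
-gG-\int\Phi\,d\mu_R-gD(\rho)=-gD(\nu-\rho)+O\big(\delta(1+\cE)\big).
\end{equation}
Moreover, $-\int h\,d\mu_R+\int P(\rho)=-\int A(\rho)+O(\bd_t)$ by \eqref{BL}. This proves $(iii)$.

In the remaining steps we assume that $\cE\le E_0$ and $\bd_t\le d_0$. In particular, $\cT$, $\cF$, $\cC_+$ and $\alpha\cN$ are bounded.

\medskip
\noindent\textbf{\underline{Step 2} (Neutrality).}
Let $c$ be one of the functions $h$, $h_-$ and $\tau(h_+)\dv u$. Each is Lipschitz and constant outside a fixed ball. We have $d(\mu_R,\nu)\le\hbar$, $D(\nu-\sigma_\psi)\lesssim\Lambda^{-1}$ and $\int cf\,d\Gamma=\int(c*\kappa)\sigma_\psi$. Hence
\begin{equation}\label{neutral}
\Big|\int c\,d\mu_R-\int cf\,d\Gamma\Big|\lesssim\hbar+\Lambda^{-1/2}+\frac\hbar b\lesssim\delta .
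\end{equation}
With $c=h_-$ this gives
\begin{equation}\label{outside}
\int h_-\,d\mu_R\le\cF+C\delta .
\end{equation}
With $c=h$, using also Lemma \ref{lem:stress}, \eqref{F} and \eqref{relgrav}, it gives
\begin{equation}\label{Vdec}
\cV=\cF+\cC_+-gD(\nu-\rho)+O(\delta).
\end{equation}

\medskip
\noindent\textbf{\underline{Step 3} (Proof of $(i)$).}
Fix $k_0\ge1$ such that $T\ge2\sup h$ on $\B^c$. There $f_*=0$ and $|p|\lesssim T-h$. So, by \eqref{fast},
\begin{equation}\label{fastF}
\int\sigma_{\gamma_>}^{4/3}\lesssim\int_{\B^c}|p|f\,d\Gamma\lesssim\cF .
\end{equation}
The function $A''$ is bounded below by a positive constant on bounded sets. Also $h=A'(\rho)$ if $\rho>0$, and $h\le A'(0)$ if $\rho=0$. The bathtub principle therefore yields, for every $y$,
\[
\int_\B(T-h)(f-f_*)\frac{dp}{4\pi^3}\ge A(\rho_<)-A(\rho)-h\,(\rho_<-\rho)\gtrsim(\rho_<-\rho)^2 .
\]
It follows that
\begin{equation}\label{slowF}
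\|\rho_<*\kappa-\rho\|_{L^2}^2\lesssim\cF+\delta .
\end{equation}

For $0<r\le1$, split $|x|^{-1}=U_1+U_2$, where
\[
U_1=\frac2{\sqrt\pi}\int_{1/r}^\infty e^{-s^2|x|^2}ds,\qquad U_2=\frac2{\sqrt\pi}\int_0^{1/r}e^{-s^2|x|^2}ds .
\]
Both kernels are positive definite. Write $D=D_1+D_2$ accordingly. The kernel $U_2$ has bounded derivatives of all orders, so two applications of \eqref{BL} give $D_2(\nu-\rho)\le C_r(\bd_t+\hbar)^2$. For $D_1$ we decompose
\[
\nu-\rho=(\nu-\sigma_{\gamma'})+\sigma_{\gamma_>}+(\rho_<*\kappa-\rho).
\]
By \eqref{Ca} and \eqref{cost}, $D_1(\nu-\sigma_{\gamma'})\le D(\nu-\sigma_{\gamma'})\lesssim\Lambda^{-1}$. Since $\|U_1\|_{L^2}\lesssim r^{1/2}$ and $\|U_1\|_{L^1}\lesssim r^2$, Young's inequality together with \eqref{fastF} and \eqref{slowF} gives
\[
D_1(\nu-\rho)\lesssim\delta+r^{1/2}\cF^{3/2}+r^2\cF .
\]
As $\cF$ is bounded, we can fix $r$ so small that
\begin{equation}\label{Dbound}
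(1+g)D(\nu-\rho)\le\tfrac12\cF+C(\bd_t^2+\delta).
\end{equation}
For $C_*$ large, \eqref{Vdec}, \eqref{Dbound} and \eqref{outside} prove $(i)$. They also give $D(\nu-\rho)\lesssim\cW$.

\medskip
\noindent\textbf{\underline{Step 4} (Coulomb and gravitational stresses).}
By \eqref{Cb} and $(i)$, $|\nabla_u\cC|\lesssim\cW$. The gravitational terms in \eqref{Vdot} add up to $-g$ times
\[
I_1\coloneqq\nabla_uG-\int u\cdot\nabla\phi_\rho\,d\mu_R-\int\partial_t\phi_\rho\,(d\mu_R-\rho\,dx).
\]
Put $\varsigma=\nu-\rho$. By Lemma \ref{lem:points}, with $\|\tilde u-u\|_{L^\infty}\lesssim\hbar$,
\[
\nabla_uG=\int\varsigma\,\tilde u\cdot\nabla\phi_\varsigma+\int\nu\,\tilde u\cdot\nabla\phi_\rho+\int\rho\,\tilde u\cdot\nabla\phi_\varsigma .
\]
The first term is $O(D(\varsigma))$ by \eqref{maxwell}. The second is $\int u\cdot\nabla\phi_\rho\,d\mu_R+O(\hbar)$. In the third we may replace $\tilde u$ by $u$, at the cost $O(\hbar D(\varsigma)^{1/2})=O(\hbar)$. The continuity equation then gives
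\[
\int\rho\,u\cdot\nabla\phi_\varsigma=\int\varsigma\,\partial_t\phi_\rho=\int\partial_t\phi_\rho\,(d\mu_R-\rho\,dx)+O(\hbar).
\]
Hence $|I_1|\lesssim D(\nu-\rho)+\hbar\lesssim\cW$.

\medskip
\noindent\textbf{\underline{Step 5} (Electron stress).}
The remaining terms in \eqref{Vdot} are
\[
I_2\coloneqq\nabla_u\cT-\int(\partial_th+u\cdot\nabla h)\,d\mu_R+\frac d{dt}\int P(\rho)\,dx .
\]
By the continuity equation and \eqref{thermo},
\[
\frac d{dt}\int P(\rho)\,dx=\int\big(P(\rho)-\rho P'(\rho)\big)\dv u\,dx=\int\big(\tau(T)-\tau(h_+)\big)(\dv u)f_*\,d\Gamma .
\]
By \eqref{regular}, \eqref{neutral} and $(i)$,
\[
-\int(\partial_th+u\cdot\nabla h)\,d\mu_R=\int\tau(h_+)(\dv u)f\,d\Gamma+O(\cW).
\]
Finally, we use Lemma \ref{lem:stress} and $\nabla u:\Pi=\Sigma:\Pi+\tau(T)\dv u$. Altogether,
\[
I_2=-\int(\Sigma:\Pi)f\,d\Gamma-\int\big(\tau(T)-\tau(h_+)\big)(\dv u)(f-f_*)\,d\Gamma+O(\cW).
\]
The second integral is $O(\cF)$, because $|\tau(T)-\tau(h_+)|\le|T-h|$.

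For the first integral, note that $|\Sigma:\Pi|\lesssim T$. If the solution is shear-free, only the set $\{h\le0\}$ contributes. There $Tf\le|T-h||f-f_*|$, so the integral is $O(\cF)$.

Suppose instead that $\cE\le E(R)+\alpha$. The contribution of $\B^c$ is $O(\cF)$ by \eqref{fastF}. Since $\Sigma$ is traceless and $f'$ is radial in $p$, we have $\int(\Sigma:\Pi)f'\,d\Gamma=0$. So Proposition \ref{prop:iso} gives
\[
\Big|\int_\B(\Sigma:\Pi)f\,d\Gamma\Big|\lesssim\int_\B T|f-f'|\,d\Gamma\lesssim\alpha^{1/7}+\cC_+\lesssim\cW .
\]
In both cases $|I_2|\lesssim\cW$, and $(ii)$ is proved.
\end{proof}

\subsection{The Born-Oppenheimer surface}
Let $\cV(t,R)$ and $\cW(t,R)$ be defined as above, with $E(R)$ in place of $\cE(R,\psi)$. Taking the infimum over $\psi$, we see that
\begin{equation}\label{WBO}
\int h_-\,d\mu_R+\bd_t^2+\delta\lesssim\cW(t,R),
\end{equation}
and that Proposition \ref{prop:key} $(iii)$ holds with $E$ in place of $\cE$. The surface $E$ need not be smooth, and we do not assume that the infimum defining it is attained. The next lemma suffices.

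\begin{lemma}\label{lem:BO}
Fix $t$ and let $X_s$ be the flow of $u(t)$. For every configuration $R$, the function $s\mapsto\log(1+E(X_sR))$ is Lipschitz, with a constant independent of $R$. For almost every $R$, the derivative $\nabla_uE(R)$ exists and $\dot\cV(t,R)\le C\cW(t,R)$.
\end{lemma}

\begin{proof}
By \eqref{rough}, $1+\cE(X_sR,\psi_s)\le e^{C|s|}(1+\cE(R,\psi))$. Taking the infimum over $\psi$ and using the group property gives the first claim. Thus every orbit meets the set where $\nabla_uE$ does not exist for a null set of times. Since each $X_s$ is a diffeomorphism, this set is null by Fubini's theorem.

Let $R$ be outside this set. For small $s>0$, choose $\psi$ with $\cE(R,\psi)\le E(R)+s^2$. Then
\[
E(X_sR)-E(R)\le s^2+\int_0^s(\nabla_u\cE)(X_{s'}R,\psi_{s'})\,ds' .
\]
By the Lipschitz bounds, $\cE(X_{s'}R,\psi_{s'})$ and $E(X_{s'}R)$ both tend to $E(R)$ as $s\to0$, uniformly for $s'\in[0,s]$. So for small $s$, Proposition \ref{prop:key} $(ii)$ applies to every pair $(X_{s'}R,\psi_{s'})$. The terms of $\cW$ and $\dot\cV$ other than $\cE$ and $\nabla_u\cE$ do not involve $\psi$ and are continuous in the configuration. Dividing by $s$ and letting $s\to0$ gives the claim.
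\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

We treat the two models together. Put $\iota=0$ for the Born-Oppenheimer model and $\iota=\eta/\hbar$ for the full model. The left-hand sides in Theorems \ref{thm:BO} and \ref{thm:full} are at most $2$, so we may assume that $\varepsilon_0+\delta+\iota$ is small.

Let $\tilde\bH$ be obtained from $\bH$ by replacing $G$ with $\chi_1G$. It has the same form domain $\cQ$. Let $\tilde\Psi_t$ solve \eqref{Sch} with $\tilde\bH$ and $\tilde\Psi_0=\Psi_0$, and write $\langle\cdot\rangle_t$ for expectations in $\tilde\Psi_t$. In the full model, the expectation of a function of $(R,\psi)$ is understood fiberwise: we take $\psi=\tilde\Psi_t(R,\cdot)/\|\tilde\Psi_t(R,\cdot)\|$ and integrate against $\|\tilde\Psi_t(R,\cdot)\|^2dR$. For $\cE$ and $\nabla_u\cE$ this is the usual expectation of the corresponding quadratic forms. Define
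\[
\cH(t)\coloneqq\langle\cK_t\rangle_t+\langle\cW\rangle_t .
\]

\begin{lemma}[Relative energy inequality]\label{lem:gronwall}
We have $\sup_{0\le t\le t_1}\cH(t)\lesssim\varepsilon_0+\delta+\iota$.
\end{lemma}

\begin{proof}
\noindent\textbf{\underline{Step 1} (Mass and momentum balance).}
We have $\tilde\Psi\in C(\R;\cQ)\cap C^1(\R;\cQ^*)$, and $\langle\tilde\bH\rangle_t$ is constant. If $O$ and $O^*$ are bounded on $\cQ$, then
\begin{equation}\label{heis}
\frac d{dt}\langle O\rangle_t=\frac{iK}\eta\langle[\tilde\bH,O]\rangle_t
\end{equation}
in the sense of forms. Put $w_k=v_k-u(t,R_k)$. For a bounded Lipschitz function $F(t,R)$, \eqref{heis} and mollification give, for almost every $t$,
\begin{equation}\label{mass}
\frac d{dt}\langle F\rangle_t=\langle(\partial_t+\nabla_u)F\rangle_t+\sum_k\re\big\langle(\nabla_{R_k}F)\tilde\Psi_t,w_k\tilde\Psi_t\big\rangle .
\end{equation}

For a vector field $u$, let $\mathbf L_u$ be the sum of $L_u$ over all particles of the model, and put
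\[
\cJ_u\coloneqq-\frac{i\eta}K\mathbf L_u=\frac1{2K}\sum_k\big(u(R_k)\cdot v_k+v_k\cdot u(R_k)\big)+\cJ^{\rm e}_u .
\]
The electronic part $\cJ^{\rm e}_u$ is zero in the Born-Oppenheimer model. In the full model, Schur's test with \eqref{xibar} and Proposition \ref{prop:key} $(i)$ give
\begin{equation}\label{Je}
|\langle\cJ^{\rm e}_u\rangle_t|\lesssim\iota\|u\|_{H^3}\langle1+\cT\rangle_t\lesssim\iota\|u\|_{H^3}(1+\cH(t)).
\end{equation}
In particular $\cJ_u$ is a bounded form on $\cQ$, depending linearly and continuously on $u\in H^3$.

Freeze $u$ at one time and put $\mathbf U_s=e^{-s\mathbf L_u}$. This is a strongly continuous group on $\cQ$. The forms $s^{-1}(\mathbf U_s^*\tilde\bH\mathbf U_s-\tilde\bH)$ are uniformly bounded on $\cQ$ for $0<|s|\le1$, and they converge on each vector to a form $\tilde\bH'_u$. For the kinetic energies this follows from Lemma \ref{lem:stress} and from
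\[
[L_u,v^j]=-(\partial_ju_i)v^i+\frac{i\eta}2\,\partial_j\dv u ,
\]
where $v^j$ are the components of one $v_k$. For the potentials it follows by dominated convergence, using Lemma \ref{lem:BO} for $E$. Apply \eqref{heis} to $O=(\mathbf U_s-1)/s$, integrate in time and let $s\to0$. For the frozen field we get $\frac d{dt}\langle\cJ_u\rangle_t=-\langle\tilde\bH'_u\rangle_t$. Since $u\in C^1([0,t_1];H^3)$, the function $\langle\cJ_{u(t)}\rangle_t$ is therefore differentiable with the bounded derivative
\begin{equation}\label{momentum}
\frac d{dt}\langle\cJ_{u(t)}\rangle_t=\langle\cJ_{\partial_tu}\rangle_t-\langle\tilde\bH'_{u(t)}\rangle_t .
\end{equation}

Write $\mathcal Y$ for $E-g\chi_1G$ or $\cE-g\chi_1G$, according to the model. The commutator above gives
\begin{equation}\label{Hprime}
\langle\tilde\bH'_u\rangle_t=\langle\nabla_u\mathcal Y\rangle_t-\frac1K\sum_k\re\big\langle v_k^j\tilde\Psi_t,\partial_ju_i(R_k)v_k^i\tilde\Psi_t\big\rangle+O\big(\eta\langle\cK_t\rangle_t^{1/2}\big).
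\end{equation}
Here, in the term containing $\partial_j\dv u$, we replaced $v_k$ by $w_k$. This does not change its real part.

\medskip
\noindent\textbf{\underline{Step 2} (Gronwall's inequality).}
We have
\[
\langle\cK_t+\mathcal Y-\cJ^{\rm e}_u\rangle_t=\langle\tilde\bH\rangle_t-\langle\cJ_u\rangle_t+\frac1{2K}\sum_k\langle|u(R_k)|^2\rangle_t .
\]
We differentiate this using \eqref{momentum}, \eqref{Hprime} and \eqref{mass}, and substitute $v_k=w_k+u(R_k)$. The result is
\begin{align*}
\frac d{dt}\langle\cK_t+\mathcal Y-\cJ^{\rm e}_u\rangle_t={}&\langle\nabla_u\mathcal Y\rangle_t-\frac1K\sum_k\re\big\langle w_k^j\tilde\Psi_t,\partial_ju_i(R_k)w_k^i\tilde\Psi_t\big\rangle\\
&-\frac1K\sum_k\re\big\langle(\partial_tu+u\cdot\nabla u)(R_k)\tilde\Psi_t,w_k\tilde\Psi_t\big\rangle\\
&-\langle\cJ^{\rm e}_{\partial_tu}\rangle_t+O\big(\eta\langle\cK_t\rangle_t^{1/2}\big).
\end{align*}
We add \eqref{mass} for $F=\cV-\mathcal Y$. With $\mathbf r\coloneqq\partial_tu+u\cdot\nabla u+\nabla(h+\Phi)$ and $\eta\le\delta$, we obtain
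\begin{align*}
\frac d{dt}\langle\cK_t+\cV-\cJ^{\rm e}_u\rangle_t\le{}&\langle\dot\cV\rangle_t-\frac1K\sum_k\re\big\langle\mathbf r(R_k)\tilde\Psi_t,w_k\tilde\Psi_t\big\rangle\\
&-\langle\cJ^{\rm e}_{\partial_tu}\rangle_t+C\big(\langle\cK_t\rangle_t+\delta\big).
\end{align*}
By Lemma \ref{lem:BO} or Proposition \ref{prop:key} $(ii)$, $\langle\dot\cV\rangle_t\le C\langle\cW\rangle_t$. By \eqref{regular}, the term with $\mathbf r$ is at most $C\langle\cK_t+\int h_-d\mu_R\rangle_t$. This is $O(\cH)$ by \eqref{WBO} or Proposition \ref{prop:key} $(i)$.

It remains to treat $\bd_t^2$. The function $\bd_t(R)$ is Lipschitz in $(t,R)$, and $\sum_k|\nabla_{R_k}\bd_t|^2\le K^{-1}$. The density $\rho$ is transported by the flow of $u$. Pushing an optimal coupling forward by this flow shows that $(\partial_t+\nabla_u)\bd_t\le\|\nabla u\|_{L^\infty}\bd_t$ at every point of differentiability. So \eqref{mass} gives
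\[
\frac d{dt}\langle\bd_t^2\rangle_t\le C\langle\bd_t^2+\cK_t\rangle_t\le C\cH .
\]
Integrating in time and using \eqref{Je}, we arrive at
\[
\cH(t)\le\cH(0)+C\iota\big(1+\cH(0)+\cH(t)\big)+C\int_0^t\cH(s)\,ds .
\]
By Proposition \ref{prop:key} $(iii)$, $\cH(0)\lesssim\varepsilon_0+\delta$. Since $\iota$ is small, Gronwall's inequality completes the proof.
\end{proof}

We can now remove the cutoff.

\begin{proof}[Proof of Theorems \ref{thm:BO} and \ref{thm:full}]
Put $\varepsilon=\varepsilon_0+\delta+\iota$. By Lemma \ref{lem:gronwall},
\begin{equation}\label{tilde}
\langle\bd_t^2+\cK_t\rangle_t\lesssim\varepsilon .
\end{equation}
The potentials of $\bH$ and $\tilde\bH$ agree on the support of $\chi_0$. Hence
\begin{align*}
\frac d{dt}\langle\Psi_t,\chi_0\tilde\Psi_t\rangle&=\frac i{2\eta}\sum_k\big\langle\Psi_t,[\,|v_k|^2,\chi_0]\tilde\Psi_t\big\rangle\\
&=\Big\langle\Psi_t,\Big(\sum_k\nabla_{R_k}\chi_0\cdot w_k+\nabla_u\chi_0-\frac{i\eta}2\sum_k\Delta_{R_k}\chi_0\Big)\tilde\Psi_t\Big\rangle .
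\end{align*}
No derivative falls on $\Psi_t$, of which we only use that it is normalized. The functions $\nabla_u\chi_0$ and $1-\chi_0$ are bounded and vanish where $\bd_t\le d_0$, so they are $O(\bd_t)$. By \eqref{chi} and \eqref{tilde},
\[
\Big|\frac d{dt}\langle\Psi_t,\chi_0\tilde\Psi_t\rangle\Big|+\|(1-\chi_0)\tilde\Psi_t\|\lesssim\langle\cK_t\rangle_t^{1/2}+\langle\bd_t^2\rangle_t^{1/2}+\eta\lesssim\varepsilon^{1/2}.
\]
Since $\Psi_0=\tilde\Psi_0$, it follows that
\begin{equation}\label{norm}
\|\Psi_t-\tilde\Psi_t\|^2=2-2\re\langle\Psi_t,\tilde\Psi_t\rangle\lesssim\varepsilon^{1/2}.
\end{equation}
The operator $O=\bd_t+\min\{1,\cK_t\}$ satisfies $0\le O\le2$. By \eqref{tilde} and \eqref{norm},
\[
\langle\Psi_t,O\Psi_t\rangle\le2\langle O\rangle_t+4\|\Psi_t-\tilde\Psi_t\|^2\lesssim\varepsilon^{1/2}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:sea}
The functions $f$ and $f_*$ have the same integral. So, for every $\lambda>0$,
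\[
\int|f-f_*|\,d\Gamma=2\int f_*(1-f)\,d\Gamma\le\frac{2\cF}\lambda+C\lambda ,
\]
and therefore $\int|f-f_*|\,d\Gamma\lesssim\cW^{1/2}$. By Lemma \ref{lem:gronwall} and \eqref{norm}, as $\varepsilon\to0$ the Husimi function of the electrons converges in $L^1$ to $\one_{\{T(p)<h(t,x)\}}$. In the Born-Oppenheimer model this holds in probability, for any choice of electronic states whose energies exceed $E(R)$ by at most $\alpha$.
\end{remark}

\begin{proof}[Proof of Proposition \ref{prop:data}]
Write $\rho_0,u_0$ for the data, and let $\gamma=\Op(f_*|_{t=0})$. Then $0\le\gamma\le1$, $\Tr\gamma=N$, $\sigma_\gamma=\rho_0*\kappa$ and $\cT(\gamma)\le\int A(\rho_0)+b$. Draw $\psi$ from the mixture given by Lemma \ref{lem:known} $(iii)$. Independently, draw $y_1,\dots,y_K$, independent with law $\rho_0$, and set
\[
\Psi_0=\psi\otimes\prod_k\varphi_{0,0}(R_k-y_k)\,e^{iu_0(y_k)\cdot R_k/\eta}.
\]
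Let $\mathbb E$ denote the average over these choices together with the quantum expectation. Under $\mathbb E$, the $R_k$ are independent with law $\sigma_\gamma$, and independent of the electrons. Hence
\begin{gather*}
\mathbb E\,\cC\le\Lambda\Big(1-2+\frac{K-1}K\Big)D(\sigma_\gamma)\le0,\\
\mathbb E\,\cK_0\lesssim\Big(\frac{\eta b}\hbar\Big)^2+\Big(\frac\hbar b\Big)^2\lesssim\delta .
\end{gather*}
Cover the support of $\rho_0$ by $O(s^{-3})$ cubes of side $s=K^{-1/7}$, and match the mass of $\mu_y$ and $\rho_0$ within each cube as far as possible. The unmatched mass has expectation $O(s^{-3/2}K^{-1/2})$. Therefore
\[
\mathbb E\,\bd_0^2\lesssim\Big(\frac\hbar b\Big)^2+s^2+s^{-3/2}K^{-1/2}\lesssim\alpha^{3/7}\le\delta^2 .
\]
Thus $\mathbb E(\cE-\int A(\rho_0))\le b$. By Proposition \ref{prop:key} $(i)$ and $(iii)$, the negative part of $\cE-\int A(\rho_0)$ is $O(\bd_0+\delta)$. So its positive part has average $O(\delta)$, and some choice of $\psi$ and $y$ gives $\varepsilon_0\lesssim\delta$. For the Born-Oppenheimer model we take the nuclear factor of this state, since $E\le\cE$.

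If $u_0=\nabla S$, we use instead the nuclear state $(\sqrt{\sigma_\gamma}\,e^{iS/\eta})^{\otimes K}$. The $R_k$ have the same law as before. By convexity, $2\,\mathbb E\,\cK_0=\eta^2\|\nabla\sqrt{\sigma_\gamma}\|_{L^2}^2\le\eta^2\|\nabla\sqrt\kappa\|_{L^2}^2\lesssim b^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:collapse}]
We recall the construction of \cite{GW}. For $m=0$ we have $\rho=h_+^3/(3\pi^2)$ and $P'(\rho)=h_+/3$. Let $\vartheta_s$ be the radial solution of
\[
\Delta\vartheta_s+\vartheta_s^3=s,\qquad\vartheta_s(0)=1 .
\]
The Lane-Emden function $\vartheta_0$ has a simple first zero. So does $\vartheta_s$ for small $s>0$, and this zero depends continuously on $s$. Let $\Omega_s$ be the ball which it bounds. Define $a>0$ and $g(s)$ by
\[
a^3\int_{\Omega_s}\vartheta_s^3=3\pi^2,\qquad g(s)=\frac{3\pi}{4a^2}.
\]
Put $\rho_0=\varrho(a\vartheta_s)\one_{\Omega_s}$. Then $\Delta(a\vartheta_s-g(s)\phi_{\rho_0})=as$ in $\Omega_s$, and by radial symmetry
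\begin{equation}\label{profile}
\nabla\big(a\vartheta_s-g(s)\phi_{\rho_0}\big)=\frac{as}3\,x\qquad\text{in }\Omega_s .
\end{equation}
Multiplying by $\rho_0\,x$ and integrating gives
\[
g(s)D(\rho_0)-\int A(\rho_0)=\frac{as}3\int|x|^2\rho_0 .
\]
By \eqref{gc}, $g(s)>g_c$ for $s>0$. Also $g(0)=g_c$, because the Lane-Emden density is an optimizer of \eqref{gc} \cite{LO,LY}. By continuity, the values $g(s)$ with small $s>0$ cover an interval $(g_c,g_1)$.

Let $\ddot\lambda=-as/(3\lambda^2)$ with $\lambda(0)=1$ and $\dot\lambda(0)=0$. Then $\lambda$ decreases strictly and reaches zero at a finite time $t_c$. By \eqref{profile}, the pair
\[
h=\frac a\lambda\,\vartheta_s\Big(\frac x\lambda\Big),\qquad u=\frac{\dot\lambda}\lambda\,x
\]
solves \eqref{EP} in $\lambda(t)\Omega_s$. By Remark \ref{rem:examples} $(i)$ it extends to a regular solution on every $[0,t_1]$ with $t_1<t_c$, and the extension can be chosen with $u(0)=0$. It is shear-free, so Theorem \ref{thm:full} applies.
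\end{proof}

\begin{remark}
Theorem \ref{thm:full} remains true if the electron mass in the Hamiltonian is some $m'\in[0,1]$ different from the mass $m$ in \eqref{EOS}, provided that $|m-m'|$ is added to $\delta$. Indeed, $T$ and $\Pi$ are Lipschitz in $m$, uniformly in $p$. So Lemma \ref{lem:stress} only acquires an error $O(|m-m'|)$, and Proposition \ref{prop:iso} is not used in the shear-free case. Corollary \ref{cor:collapse} therefore also covers massive electrons, when the initial Fermi momentum is large compared with their mass.
\end{remark}

\end{document}
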